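\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\X{\mathcal{X}}
\def\F{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Analytic models of measure preserving transformations]{Analytic models for all aperiodic measure preserving transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$. We show that every aperiodic transformation preserving a non-atomic infinite measure is isomorphic to a real-analytic volume preserving diffeomorphism of $\R^n$. Every aperiodic transformation preserving a probability measure is isomorphic to a volume preserving homeomorphism of the sphere $\mathbb S^n$ which is a real-analytic diffeomorphism away from one fixed point. Thus von Neumann's realization problem, whose answer on compact manifolds is negative, has a positive answer once a single point is removed.
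\end{abstract}
\maketitle

\section{Introduction}

In 1932 von Neumann made the abstract measure preserving transformation the basic object of ergodic theory \cite{vN}. The examples that motivated him were smooth and preserved a volume. The question whether the abstract theory contains anything else is usually traced to his article and is known as the realization problem: is every ergodic transformation isomorphic to a volume preserving diffeomorphism of a manifold?

If the manifold is required to be compact, the answer is no. Kushnirenko showed that the entropy must be finite \cite{Ku}, and a recent preprint constructs an ergodic transformation of entropy zero with no $C^\infty$ volume preserving model on any compact manifold \cite{Op}. These obstructions leave the problem open on non-compact manifolds, and in particular for transformations preserving an infinite measure.

We solve the problem in these cases. One manifold, $\R^3$, carries a model of every aperiodic transformation, and the model can be taken real-analytic. For an infinite measure the invariant volume is the Euclidean one. For a probability measure it is the round volume of the sphere with one point removed. No assumption on entropy or ergodicity is needed.

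The strategy comes from the work of M\'alaga Sabogal and Troubetzkoy on the infinite ergodic index of the wind-tree model \cite{MSTr}. They keep a large part of a table and complete it, far away, by a ring inside which the dynamics is understood. Finite time information on that region survives later changes made still farther away, and so it passes to a limiting table. Here the role of the ring is played by a flow box, whose dynamics is exactly that of a Rokhlin tower. The new point is that a flow box can be completed to a larger one whose orbits return to the old box at the times and places dictated by any given transformation. To do this we turn a direction transverse to the old box into a slow clock.

The closest earlier results that we know are the following. Arnoux, Ornstein and Weiss represented every ergodic \emph{flow} as a $C^\infty$ flow on an open surface built from the flow \cite{ArOrWe}; the idea of sending the discontinuities of a cutting and stacking construction to infinity is already present there. Lind and Thouvenot represented every ergodic transformation of \emph{finite entropy} by an area preserving \emph{homeomorphism} of the torus \cite{LiTh}. Particular classes of transformations have smooth models on compact manifolds \cite{AnKa,FoWe,Ka}, and our use of successive conjugacies goes back to Anosov and Katok. For typical properties of homeomorphisms see \cite{AlPr,OxUl}, and for the history of the approximation method see \cite{Tr}.

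\section{Definitions and main results}

Fix $n\ge3$. Let $I$ be either $(-\frac12,\frac12)$ (the \emph{finite case}) or $\R$ (the \emph{infinite case}), and let $\Omega:=I^n$. Lebesgue measure in any dimension is denoted by $|\cdot|$. A \emph{box} is a product of compact intervals centered at $0$ and contained in $I$.

By a \emph{system} we mean an invertible measure preserving transformation $T$ of a non-atomic, $\sigma$-finite standard measure space $(X,\mu)$ with $\mu(X)=|\Omega|$. It is \emph{aperiodic} if its periodic points form a null set. Every ergodic system is aperiodic. Measurable sets and maps are considered modulo null sets.

For $O\subset\R^k$ let $\Aut(O)$ be the group of invertible transformations of $O$ preserving Lebesgue measure. It is a topological group for the weak topology, in which $S_j\to S$ means that $|S_jA\triangle SA|\to0$ whenever $|A|<\infty$. If $O$ is open, $\D(O)\subset \Aut(O)$ denotes the group of time one maps of smooth, time dependent, divergence free vector fields with compact support in $O$.

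We need two groups of classical facts. Proofs are included in the appendix.

\begin{proposition}\label{tools}
Let $k\ge2$ and let $O\subset\R^k$ be open.
\begin{enumerate}
\item Let $C\subset O$ be compact and let $V$ be a smooth divergence free field on a convex open set containing $O$. There is a divergence free field with compact support in $O$ which equals $V$ near $C$. It can be chosen to depend linearly and continuously on $V$, with support in a fixed compact set.
\item Let $C\subset O$ be compact and convex. Let $e_j$ be smooth volume preserving maps which are defined on a fixed neighborhood of $C$ and tend to the identity in $C^\infty$. Then for large $j$ there are $\tilde e_j\in\D(O)$, supported in a fixed compact set, with $\tilde e_j=e_j$ near $C$ and $\tilde e_j\to\id$ in $C^\infty$.
\item If $O$ is bounded and connected, then $\D(O)$ is dense in $\Aut(O)$.
\end{enumerate}
\end{proposition}

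\begin{proposition}\label{tower}
Let $T$ be an aperiodic system, let $N\ge1$ and $\delta>0$, and let $\mathcal P$ be a finite family of sets of finite measure. There is a set $B_1$ such that $B_1,TB_1,\dots,T^NB_1$ are disjoint and
$$\mu(T^jB_1\cap P)\ge(1-\delta)\frac{\mu(P)}{N+1}\qquad(0\le j\le N,\ P\in\mathcal P).$$
In the infinite case one can have $\mu(B_1)=\infty$.
\end{proposition}

Let $\tau_a$ be the translation by $a>0$ in the first coordinate. A \emph{flow box} is a triple $(\Phi,K,a)$, where $\Phi$ is a smooth volume preserving diffeomorphism of $\Omega$ and
$$K=[-Ma/2,Ma/2]\times Y$$
is a box, with $M\ge2$ an integer and $\tau_aK\subset\Omega$. We write $\K$ both for the triple and for the set $\Phi(K)$. The \emph{map} of the flow box, defined near $\K$, and its \emph{core} are
$$f_\K:=\Phi\tau_a\Phi^{-1},\qquad \K^\circ:=\Phi\big(\inte K\cap\tau_a(\inte K)\big).$$

\begin{theorem}\label{main}
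Every aperiodic system is isomorphic to a real-analytic diffeomorphism of $\Omega$ preserving Lebesgue measure.
\end{theorem}

The smooth version of the construction can be started from any flow box. Give the group of smooth volume preserving diffeomorphisms of $\Omega$ the topology of $C^\infty$ convergence on compact sets, which is completely metrizable. Let $\X$ be the set of those $f$ which, on every compact set $C$, are $C^\infty$ limits of maps $f_\K$ with $C\subset\inte\K$. This set is closed, hence a Baire space. In the infinite case it is the closure of the conjugacy class of a translation.

\begin{theorem}\label{ext}
Let $\K$ be a flow box and let $C\subset\inte\K$ be compact. Every aperiodic system is isomorphic to some $f\in\X$ with $f=f_\K$ on $C$. In particular the models of any one aperiodic system are dense in $\X$.
\end{theorem}

\begin{remark}
In both theorems the isomorphism is with the volume of the whole of $\Omega$, not with its restriction to an invariant subset.
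\end{remark}

\subsection{The question posed by von Neumann}

In the finite case Theorem \ref{main} can be stated on a compact manifold.

\begin{corollary}\label{sphere}
Every aperiodic transformation of a standard probability space is isomorphic to a homeomorphism of $\mathbb S^n$ which preserves the normalized round volume, fixes a point $p$, and is a real-analytic diffeomorphism of $\mathbb S^n\setminus\{p\}$.
\end{corollary}

\begin{proof}
The inverse of the Gaussian distribution function, applied in each coordinate, identifies the open cube with Gaussian $\R^n$. Stereographic projection identifies $\mathbb S^n\setminus\{p\}$ with $\R^n$ equipped with a density proportional to $(1+\|z\|^2)^{-n}$. For each of these two measures the mass of the ball of radius $r$ is $\psi(r)^n$, where $\psi:\R\to(-1,1)$ is an odd analytic diffeomorphism. The radial map matching these masses is therefore an analytic diffeomorphism, also at the origin, and it carries one measure to the other. Transport the model of Theorem \ref{main} by these maps. Any homeomorphism of $\mathbb S^n\setminus\{p\}$ extends to $\mathbb S^n$ by fixing $p$.
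\end{proof}

By \cite{Ku} the exceptional point cannot be dispensed with, and by \cite{Op} this remains so for transformations of entropy zero.

In the infinite case, every behavior of abstract infinite ergodic theory is now seen to occur for analytic diffeomorphisms of $\R^3$. For example, the \emph{ergodic index} of $T$ is the supremum of the $j$ for which the $j$-fold product $T\times\dots\times T$ is ergodic. Kakutani and Parry showed that it can take any value $1,2,\dots,\infty$ \cite{KaPa}, so the same is true of these diffeomorphisms. The typical value is the one found for wind-tree tables in \cite{MSTr}.

\begin{corollary}
The diffeomorphisms of infinite ergodic index form a dense $G_\delta$ subset of $\X$.
\end{corollary}

\begin{proof}
The ergodic elements of $\Aut(\Omega^j)$ form a $G_\delta$ set (see \cite{Ha} for finite and \cite{ChKa} for infinite measure), and $f\mapsto f\times\dots\times f$ is continuous from $\X$ to $\Aut(\Omega^j)$. So our set is a $G_\delta$. It is dense by Theorem \ref{ext}, applied to a Bernoulli shift in the finite case and to an example from \cite{KaPa} in the infinite case.
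\end{proof}

\section{Proof of realization results}

We construct a sequence of flow boxes exhausting $\Omega$, each of them identified with a Rokhlin tower of $T$. Proposition \ref{step} passes from one box to the next while changing the identification very little. Proposition \ref{analytic} then makes the map analytic.

\begin{proposition}\label{step}
Let $\K$ be a flow box and let $S\in\Aut(\Omega)$ be aperiodic, with $S=f_\K$ on $\K$. Let $C\subset\inte\K$ and $C'\subset\Omega$ be compact, let $\F$ be a finite family of measurable subsets of $\K$, let $A\subset\Omega$ have finite measure, and let $\e>0$. Then there are a flow box $\K'$ and $\rho\in\Aut(\Omega)$ such that
\begin{enumerate}
\item $C\cup C'$ lies in the core of $\K'$,
\item $f_{\K'}=f_\K$ near $C$,
\item $\rho S\rho^{-1}=f_{\K'}$ on $\K'$,
\item $|\rho F\triangle F|<\e$ for all $F\in\F$, and $|\rho A\setminus\K'|<\e$.
\end{enumerate}
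\end{proposition}

The idea is to let the last coordinate advance by a small constant at each step. Inside a slice of that coordinate, an orbit either travels through the old box or waits outside it until $S$ calls it back. However complicated this routing is, the last coordinate keeps increasing, so the result is again a flow box.

\begin{proof}
After conjugating by $\Phi$ we may suppose that $\K=K=\Lambda\times Y$, where $\Lambda=[-Ma/2,Ma/2]$, and that $S=\tau:=\tau_a$ on $K$. Enlarge $C'$ so that it contains $K\cup\tau K$. Write points of $\Omega$ as
$$(x,y,w)\in I\times I^{n-2}\times I,\qquad u:=(x,y).$$
We also write $\tau$ for the translation $(x,y)\mapsto(x+a,y)$.

Cut $\Lambda$ into intervals $\Lambda_p$ of length $a/r$, with $r$ an integer, and cut $Y$ into small rectangular pieces $Y_i$. Call the sets $P=\Lambda_p\times Y_i$ \emph{cells}. For each cell $P$, the set $\tau P$ is a cell or lies outside $K$. We take the cells so small that each $F\in\F$ differs from a union of cells by a set of measure less than $\e/4$. Fix a small $\beta>0$ with $16\beta|K|<\e$ and $\beta|A|<\e$. To obtain (4) it is enough to arrange that
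\begin{equation}\label{goal}
\sum_P|\rho P\triangle P|<8\beta|K|,\qquad|\rho A\setminus\K'|\le\beta|A|.
\end{equation}

\medskip\noindent\emph{Step 1: making the cells almost independent of $w$.}
Choose a centered compact interval $J\subset I$ whose interior contains the $w$-projection of $C'$. In the finite case we require $|J|>1-\beta/2$. For a suitable $\lambda>1$ the linear map
$$L(y,w):=(\lambda^{-1}y_1,y_2,\dots,y_{n-2},\lambda w)$$
sends $Y$ onto a box $Y''\times J$. Let $Y'\subset Y''$ be the homothetic box with $|Y'|=(1-\beta)|Y''|$. If $\beta$ was chosen small enough, depending only on $C$ and $Y$, there is a box $Y^-$ which contains the projection of $C$ in its interior and satisfies
$$|Y^-|>(1-2\beta)|Y|,\qquad LY^-\subset\inte(Y'\times J).$$
Cutting off the linear field $w\partial_w-y_1\partial_{y_1}$ by Proposition \ref{tools}(1), we obtain $h_1\in\D(I^{n-2}\times\inte J)$ with $h_1=L$ on $Y^-$.

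Partition $Y'$ into sets $Y_i'$ with $|Y_i'|\,|J|=(1-\beta)|Y_i|$. Some element of $\Aut(Y'\times J)$ moves into each $Y'_i\times J$ a part of $h_1(Y_i\cap Y^-)$ of measure
$$\min\big(|Y_i\cap Y^-|,(1-\beta)|Y_i|\big)\ge|Y_i\cap Y^-|-\beta|Y_i|.$$
These amounts add up to more than $(1-3\beta)|Y|$. Since $n-1\ge2$, Proposition \ref{tools}(3) lets us approximate this element by $h_2\in\D(\inte(Y'\times J))$. Put
$$h(x,y,w):=\big(x,h_2h_1(y,w)\big),\qquad E:=\Lambda\times Y',$$
and for a cell $P=\Lambda_p\times Y_i$ put $E_P:=\Lambda_p\times Y_i'$. Then $h$ commutes with $\tau$, and
$$hC\subset\inte(E\times J),\qquad hC'\subset I^{n-1}\times\inte J.$$
The sets $E_P$ partition $E$, and $\tau E_P=E_{\tau P}$ when $\tau P$ is a cell. If the approximation is close enough, then
\begin{equation}\label{cells}
|E_P|\,|J|=(1-\beta)|P|,\qquad\sum_P|hP\cap(E_P\times J)|>(1-3\beta)|K|.
\end{equation}

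\medskip\noindent\emph{Step 2: the clock.}
Choose a box $U_0\subset I^{n-1}$ whose interior contains $E\cup\tau E$ and the $u$-projection of $hC'$. In the finite case we require $|U_0|\,|J|>1-\beta/2$. Fix a divergence free field with compact support in $\Omega$ which equals $(x/a)\partial_w$ near $h(K\cup\tau K)$, and let $s_c$ be its time $c$ map. For a large integer $N$ set
$$c:=|J|/N,\qquad\gamma:=s_c\circ h.$$
Near $h(K\cup\tau K)$ we have $s_c(x,y,w)=(x,y,w+cx/a)$. Consequently
\begin{equation}\label{tilt}
\gamma\tau\gamma^{-1}(u,w)=(\tau u,w+c)\quad\text{near }\gamma K.
\end{equation}
We fix $N\ge2/\beta$ so large that $J+[-2c,2c]\subset I$, that \eqref{cells} holds with $\gamma$ in place of $h$, and that
\begin{equation}\label{incl}
\gamma C\subset\inte(E\times J),\qquad\gamma C'\subset\inte\big(U_0\times(J\cap(J+c))\big).
\end{equation}

\medskip\noindent\emph{Step 3: the tower.}
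We claim that there are a box $U\supset U_0$ and a set $B$ with $|B|=c|U|$, such that $B,SB,\dots,S^NB$ are disjoint and
\begin{equation}\label{supply}
|S^jB\cap P|\ge(1-\beta)\frac{|P|}{N}\qquad(0\le j\le N)
\end{equation}
whenever $P$ is a cell or $P=A$. Apply Proposition \ref{tower} to these sets with some $\delta\le\beta/2$.

In the infinite case, the points $b\in B_1$ for which some $S^jb$, $0\le j\le N$, lies in $K\cup A$ form a set of finite measure. Take $U$ large and let $B\subset B_1$ be any set of measure $c|U|$ containing them. Then \eqref{supply} holds because $(1-\delta)N/(N+1)\ge1-\beta$.

In the finite case take $U=U_0$ and add $\Omega$ to the family $\mathcal P$. Since $(N+1)c|U|=(|J|+c)|U|<1$, for small $\delta$ we have
$$c|U|\le|B_1|\le\frac1{N+1}.$$
Partition $B_1$ according to which of the sets $P$ contain the points $S^jb$, $0\le j\le N$. Form $B$ by taking the proportion $c|U|/|B_1|$ of each atom. Then
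$$|S^jB\cap P|\ge(1-\delta)c|U|\,|P|=(1-\delta)|U|\,|J|\frac{|P|}N,$$
and \eqref{supply} follows.

Let $w_0:=\min J$. Identify $B$ with $U\times[w_0,w_0+c)$ by a measure preserving bijection under which each of the finitely many sets $B\cap S^{-j}P$ becomes a product $U_{j,P}\times[w_0,w_0+c)$. By \eqref{cells} and \eqref{supply}, for every cell $P$,
\begin{equation}\label{surplus}
|U_{j,P}|\ge|E_P|\qquad(0\le j\le N).
\end{equation}

\medskip\noindent\emph{Step 4: routing the orbits.}
We construct $\varphi_0,\dots,\varphi_N\in\Aut(U)$ such that
\begin{equation}\label{route}
\varphi_j^{-1}E_P\subset U_{j,P}\ \text{ for all cells }P,\qquad\varphi_{j+1}=\tau\varphi_j\ \text{ on }\varphi_j^{-1}E.
\end{equation}
The map $\varphi_0$ exists by \eqref{surplus}. After changing the identification of $B$ we may assume that it is the identity.

Given $\varphi_j$, define $\varphi_{j+1}$ on $\varphi_j^{-1}E$ by the second formula in \eqref{route}. Since $S=\tau$ on $K$, the first condition then holds at time $j+1$ for every cell contained in $\tau K$. Let $P$ be one of the other cells. It is disjoint from $SK=\tau K$. So $U_{j+1,P}$ is disjoint from $\varphi_j^{-1}E$, and $E_P$ is disjoint from $\tau E$. By \eqref{surplus} we can let $\varphi_{j+1}$ map a subset of $U_{j+1,P}$ onto $E_P$. Do this for each such cell, and extend the result arbitrarily to an element of $\Aut(U)$.

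The maps $\sigma_j:=\varphi_{j+1}\varphi_j^{-1}$, $0\le j<N$, all coincide with $\tau$ on $E$.

\medskip\noindent\emph{Step 5: the new flow box.}
By Proposition \ref{tools}(1) there is $\tilde\tau\in\D(\inte U)$ equal to $\tau$ on $E$. Then $\tilde\tau^{-1}\sigma_j$ is the identity on $E$. The open set $(\inte U)\setminus E$ is connected, again because $n-1\ge2$. So we can approximate $\tilde\tau^{-1}\sigma_j$ by some $g_j\in\D((\inte U)\setminus E)$. Let $g_j^t$, $0\le t\le1$, be the isotopy defining $g_j$. Choose a smooth function $\theta:[0,c]\to[0,1]$ which vanishes near the endpoints and equals $1$ outside a small set. Put
$$F_w:=\tilde\tau\circ g_j^{\theta(w-w_0-jc)}\qquad\text{for }w_0+jc\le w\le w_0+(j+1)c,\quad0\le j<N.$$
This is a smooth family indexed by $w\in J$, and $F_w=\tau$ on $E$.

Next let $G_w\in\D(\inte U)$, $w_0\le w\le w_0+c$, be a smooth path from the identity to $\tilde\tau$ which is constant near its endpoints. Continue it by the rule
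$$G_{w+c}:=F_wG_w\qquad(w\in J).$$
The continuation is smooth, because $G_w=\tilde\tau^{\,j}$ for $w$ near $w_0+jc$. Over the interval $(w_0+(N+1)c,w_0+(N+2)c)$ let the path return to the identity, and put $G_w=\id$ for all remaining $w$. Then $H(u,w):=(G_wu,w)$ is a volume preserving diffeomorphism of $\Omega$. It preserves $U\times J$, and on this set it conjugates the translation $(u,w)\mapsto(u,w+c)$ to
$$\hat f(u,w):=(F_wu,w+c).$$
Therefore the chart $\gamma^{-1}H$, the box $U\times J$ and the step $c$ form a flow box $\K'$, once $w$ is relabeled as the first coordinate. We have
$$\K'=\gamma^{-1}(U\times J),\qquad f_{\K'}=\gamma^{-1}\hat f\gamma\ \text{ on }\K'.$$
Assertions (1) and (2) follow from \eqref{incl} and \eqref{tilt}.

\medskip\noindent\emph{Step 6: the conjugacy.}
For $b\in B$, identified with $(u,w)\in U\times[w_0,w_0+c)$, define
$$\rho(S^jb):=\gamma^{-1}\hat f^j(u,w)\qquad(0\le j\le N).$$
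This is a measure preserving bijection between two sets of finite measure, so it extends to some $\rho\in\Aut(\Omega)$. The levels $0\le j<N$ are mapped onto $\K'$. This gives (3), and together with \eqref{supply} it gives the second inequality in \eqref{goal}.

Where $\theta(w-w_0)=1$ we have
$$\hat f^j(u,w)=\big((\tilde\tau g_{j-1})\cdots(\tilde\tau g_0)u,\ w+jc\big).$$
The number $N$ was fixed before the $g_j$ were chosen. Hence the compositions appearing here can be made as close as we like to $\sigma_{j-1}\cdots\sigma_0=\varphi_j$, and $\varphi_jU_{j,P}\supset E_P$ by \eqref{route}. Thus a suitable choice of the $g_j$ and of $\theta$ ensures that
$$\sum_P\big|(E_P\times J)\setminus\gamma\rho P\big|<\beta|K|.$$
Combining this with \eqref{cells} for $\gamma$, we get $\sum_P|\gamma\rho P\cap\gamma P|>(1-4\beta)|K|$. This is the first inequality in \eqref{goal}.
\end{proof}

For a centered closed cube $Q\subset\R^n$ let
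$$\widehat Q:=\{z+i\zeta\in\mathbb C^n:\ z\in Q,\ \|\zeta\|\le\dist(z,\partial Q)\}.$$
In the next statement the analytic maps are defined on all of $\R^n$ and need not preserve $\Omega$.

\begin{proposition}\label{analytic}
Let $\K=(\Phi,K,a)$ be a flow box and let $Q\subset\inte\K$ be a centered closed cube. Let $f$ be an analytic volume preserving diffeomorphism of $\R^n$ with $f=f_\K$ near $Q$. Then there are analytic volume preserving diffeomorphisms $g_j$ of $\R^n$, and maps $\Psi_j\in\D(\Omega)$ supported in a fixed compact set, such that
\begin{enumerate}
\item the $g_j$ extend holomorphically to a fixed neighborhood of $\widehat Q$, on which they converge uniformly to the identity,
\item $fg_j\to f_\K$ in $C^\infty$ near $\K$, and $\Psi_j\to\id$ in $C^\infty$,
\item near the flow box $(\Phi\Psi_j,K,a)$, the map $fg_j$ coincides with the map of this flow box.
\end{enumerate}
\end{proposition}

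\begin{proof}
Cutting off a constant field in the chart, extend $f_\K$ to a volume preserving diffeomorphism $f'$ of $\R^n$ with compact support in $\Omega$. The map $g:=f^{-1}f'$ is the identity on a cube $Q^+$ slightly larger than $Q$. The formulas $g^t(z):=g(tz)/t$ and $g^0:=\id$ define a smooth volume preserving isotopy which is the identity on $Q^+$. By Proposition \ref{tools}(1) we can cut off its velocity field far away. We obtain a compactly supported divergence free field $V_t$ which vanishes on $Q^+$ and whose time one map equals $g$ near $\K$.

Following Whitney \cite{Wh}, convolve with a Gaussian:
$$V_t^j(z):=\Big(\frac j\pi\Big)^{n/2}\int_{\R^n}e^{-j\sum_l(z_l-\xi_l)^2}V_t(\xi)\,d\xi.$$
These fields are entire in $z$, divergence free, and bounded on $\R^n$. They converge to $V_t$ in $C^\infty(\R^n)$, uniformly in $t$. Moreover
$$\|V_t^j(z+i\zeta)\|\le\mathrm{const}\cdot j^{n/2}\exp\Big(j\big(\|\zeta\|^2-\dist(z,\R^n\setminus Q^+)^2\big)\Big),$$
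so they tend uniformly to $0$ on a neighborhood of $\widehat Q$. Let $g_j$ be their time one maps. For large $j$ these satisfy (1) and the first half of (2).

It remains to correct the chart. Write $\tau=\tau_a$ and $K=[x_0,x_0+Ma]\times Y$. Choose a small $\eta\in(0,a/3)$ and a box $Y^+$ slightly larger than $Y$. Then $e_j:=\Phi^{-1}fg_j\Phi$ converges to $\tau$ in $C^\infty$ near $[x_0-\eta,x_0+Ma+\eta]\times Y^+$. Proposition \ref{tools}(2) gives volume preserving diffeomorphisms $\Theta_j\to\id$, supported in $\{x>x_0+\eta\}$, with
$$\Theta_j=e_j\tau^{-1}\quad\text{near }[x_0+a-\eta,x_0+a+\eta]\times Y^+.$$
For $0\le l\le M$ put
$$\Psi_j:=e_j^{\,l}\,\Theta_j\,\tau^{-l}\quad\text{on }[x_0+la-\eta,x_0+(l+1)a+\eta]\times Y^+.$$
On the overlap of the pieces $l$ and $l+1$ both formulas give $e_j^{\,l+1}\tau^{-l-1}$. So for large $j$ the map $\Psi_j$ is well defined. It preserves volume, tends to the identity, and satisfies $e_j\Psi_j=\Psi_j\tau$ near $K$. A second application of Proposition \ref{tools}(2) extends it from a neighborhood of $K\cup\tau K$ to $\Omega$.
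\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be an aperiodic system. Choose a sequence $(A_i)_{i\ge1}$ which is dense, for the distance $\mu(A\triangle A')$, among the subsets of $X$ of finite measure. Choose a similar sequence $(D_i)_{i\ge1}$ in $\Omega$, consisting of relatively compact sets.

Start with a flow box $\K_0=(\id,K,a)$ whose core contains a centered closed cube $Q_0$, and let $f_0:=\tau_a$. The set $K\cup\tau_aK$ is a tower with $M+1$ levels, and its measure is less than $|\Omega|$. By Proposition \ref{tower}, $T$ has a tower of the same height and the same measure. Hence there is a measure space isomorphism $\pi_0:X\to\Omega$ with $\pi_0T\pi_0^{-1}=f_0$ on $\K_0$. Extend $Q_0$ to an exhaustion of $\Omega$ by centered closed cubes with $Q_k\subset\inte Q_{k+1}$.

We construct flow boxes $\K_k$, analytic volume preserving diffeomorphisms $f_k$ of $\R^n$ and isomorphisms $\pi_k:X\to\Omega$ such that
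\begin{equation}\label{ind}
Q_k\subset\K_k^\circ,\qquad f_k=f_{\K_k}\text{ near }\K_k,\qquad\pi_kT\pi_k^{-1}=f_k\text{ on }\K_k.
\end{equation}
Given stage $k$, apply Proposition \ref{step} to $\K_k$ and $S=\pi_kT\pi_k^{-1}$, with $\e=2^{-k}$ and
\begin{gather*}
C=Q_k\cup f_k^{-1}Q_k,\qquad C'=Q_{k+1},\qquad A=\pi_k(A_1\cup\dots\cup A_{k+1}),\\
\F=\{\pi_kA_i\cap\K_k,\ D_i\cap\K_k:\ i\le k\}.
\end{gather*}
The set $C$ lies in $\inte\K_k$ because $Q_k$ lies in the core. We obtain a map $\rho$ and a flow box $\K'=(\Phi',K',c)$. Now apply Proposition \ref{analytic} to $\K'$, $Q_k$ and $f_k$, and for a large $j$ set
$$f_{k+1}:=f_kg_j,\qquad\K_{k+1}:=(\Phi'\Psi_j,K',c),\qquad\pi_{k+1}:=\rho_k\pi_k,$$
where $\rho_k:=\Phi'\Psi_j\Phi'^{-1}\rho$. If $j$ is large enough, then \eqref{ind} holds at stage $k+1$, and the strict inequalities of Proposition \ref{step}(4) hold for $\rho_k$ and $\K_{k+1}$.

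We impose two more conditions on $j$. First, $f_kg_j\to f_k$ in $C^\infty$ near $C$. So we may require that $f_{k+1}$ and $f_{k+1}^{-1}$ are $2^{-k}$-close in $C^1(Q_k)$ to $f_k$ and $f_k^{-1}$ respectively. Second, at each stage $l\ge1$ we fix a compact complex neighborhood $W_l\subset\widehat Q_l$ of $Q_{l-1}$, near which $f_l$ is holomorphic. For $l\le k$ we have $W_l\subset\widehat Q_k$. By induction and Proposition \ref{analytic}(1), we may require that $f_{k+1}$ is holomorphic near $W_l$ and $2^{-k}$-close to $f_k$ on $W_l$, for all $l\le k$.

It follows that on $\Omega$ the $f_k$ converge locally in $C^1$ to an analytic map $f$, and the $f_k^{-1}$ converge locally in $C^1$ to a map $f^-$. Both limits take values in $\overline\Omega$. Their Jacobians have modulus one, so they are open maps and their values lie in $\Omega$. Passing to the limit gives $ff^-=f^-f=\id$. Thus $f$ is an analytic volume preserving diffeomorphism of $\Omega$.

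Finally we check that the isomorphisms converge. For $k\ge i$, the previous stage gives $|\pi_kA_i\setminus\K_k|<2^{-k+1}$, and therefore
$$|\pi_{k+1}A_i\triangle\pi_kA_i|<5\cdot2^{-k}.$$
If in addition $D_i\subset Q_k$, then
$$\mu(\pi_{k+1}^{-1}D_i\triangle\pi_k^{-1}D_i)=|\rho_kD_i\triangle D_i|<2^{-k}.$$
So $\pi_k$ and $\pi_k^{-1}$ converge on every set of finite measure. Their limits are mutually inverse isomorphisms of measure algebras. Since the spaces are standard, they come from an isomorphism $\pi:X\to\Omega$.

If $D\subset\Omega$ is relatively compact, then $\pi_kT\pi_k^{-1}D=f_kD$ for all large $k$, by \eqref{ind}. The left side converges to $\pi T\pi^{-1}D$ and the right side converges to $fD$. Hence $\pi T\pi^{-1}=f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Run the same induction from $\K_0=\K$, omitting Proposition \ref{analytic}. Thus $\K_{k+1}=\K'$, $\rho_k=\rho$ and $f_k=f_{\K_k}$. At the first step use the given set $C$, and choose $Q_1\supset C$. For $k\ge1$ we now have $f_{k+1}^{\pm1}=f_k^{\pm1}$ near $Q_k$. The limit $f$ is therefore a smooth volume preserving diffeomorphism. It equals $f_\K$ on $C$ and equals $f_{\K_k}$ near $Q_k$, so it belongs to $\X$. The argument for the convergence of the $\pi_k$ is unchanged.
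\end{proof}

\subsection{Generalization}
Greene and Shiohama proved that two smooth volume forms on $\R^n$ with the same total mass, finite or infinite, differ by a diffeomorphism \cite{GrSh}. Hence, for $n\ge3$, any prescribed smooth volume form on $\R^n$ carries a $C^\infty$ model of every aperiodic system of the same total mass.

We do not know whether Theorem \ref{main} holds for $n=2$. Steps 1 and 5 use Proposition \ref{tools}(3) in dimension $n-1$. There is also a topological reason why the method needs $n\ge3$. The models built for Theorem \ref{ext} have no fixed point, whereas by Brouwer's translation theorem an orientation preserving homeomorphism of the plane with a recurrent point has one.

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{tools}]
(1) We may assume that $0$ lies in the convex set. Put
$$a_{il}(z):=\int_0^1t^{k-2}\big(z_lV_i(tz)-z_iV_l(tz)\big)\,dt.$$
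This matrix is antisymmetric, and since $V$ is divergence free,
$$\sum_l\partial_la_{il}(z)=\int_0^1\frac d{dt}\big(t^{k-1}V_i(tz)\big)\,dt=V_i(z).$$
Let $\chi$ be a smooth function with compact support in $O$ which equals $1$ near $C$. The field with components $\sum_l\partial_l(\chi a_{il})$ has the required properties.

(2) Assume that $0\in C$. Join the identity to $e_j$ by following first the maps
$$z\mapsto te_j(0)+\exp\big(t\log De_j(0)\big)z,\qquad0\le t\le1,$$
and then the maps
$$z\mapsto e_j(0)+\frac{e_j(tz)-e_j(0)}t,\qquad0<t\le1,$$
with time reparametrized so that the path is smooth. On a fixed convex neighborhood of $C$ this is an isotopy of volume preserving embeddings. Its velocity field is divergence free and tends to $0$ in $C^\infty$ as $j\to\infty$, on a smaller fixed convex neighborhood. Cut the field off by (1) and take the time one map.

(3) This argument is of the kind used in \cite{AnKa,BrGa}. Permutations, by translations, of finitely many congruent dyadic cubes inside $O$ are dense in $\Aut(O)$ \cite{Ha}. The closure of $\D(O)$ is a group and $O$ is connected. So it suffices to approximate the exchange of two cubes with a common face. This exchange is a composition of three half turns parallel to a coordinate plane: one of the union of the cubes, and one of each cube.

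To approximate a half turn, rescale the corresponding rectangle to $[-1,1]^2$ and put $\psi(s,t)=(1-s^2)(1-t^2)$. The level curves $0<\psi<1$ are closed and centrally symmetric. Choose a function of $\psi$ whose Hamiltonian flow has period $2$ on the curves $\delta\le\psi\le1-\delta$ and is stationary near $\psi=0$ and $\psi=1$. Its time one map is the half turn on those curves. Multiply the field by a cutoff function of the remaining coordinates which equals $1$ outside a small set, and let $\delta$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
This is a form of Rokhlin's lemma. We may discard the null sets in $\mathcal P$. Put $q:=N+1$ and let $\ell\ge3q$ be large. Call a set \emph{sparse} if its first $\ell$ iterates are disjoint. By aperiodicity, $X$ is a countable union of sparse sets. Adding their points greedily, we obtain a maximal sparse set $Z$. Almost every orbit visits $Z$, with all gaps between $\ell$ and $2\ell$. In particular $\mu(Z)=\infty$ in the infinite case.

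Let $R$ be the union of $\mathcal P$. We have
$$\sum_{i=0}^{\ell-1}\mu\Big(R\cap\bigcup_{|j|\le q}T^{i+j}Z\Big)\le(2q+1)\mu(R).$$
So if $\ell$ is large, then after replacing $Z$ by some $T^iZ$, the points of $R$ within $q$ steps of $Z$ have measure less than $\delta\min_{P\in\mathcal P}\mu(P)$.

Partition $Z$ into finitely many pieces, according to the return time and to the sets of $\mathcal P$ visited at each time before the return. Split each piece into $q$ parts of equal measure, finite or infinite, numbered $s=0,\dots,q-1$. In the column over part $s$, put into $B_1$ those of the levels $s,s+q,s+2q,\dots$ which are followed by at least $q-1$ further levels of that column. Then $B_1,\dots,T^NB_1$ are disjoint, and $\mu(B_1)\ge\mu(Z)$.

Now fix $0\le j\le N$, and consider a level over one of the pieces which is more than $q$ steps away from $Z$. It belongs to $T^jB_1$ over exactly one of the $q$ parts. Summing over the levels contained in $P$ gives the stated inequality.
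\end{proof}

\begin{thebibliography}{ArOrWe}

\bibitem[AlPr]{AlPr} S.~Alpern and V.~S.~Prasad, \emph{Typical dynamics of volume preserving homeomorphisms}, Cambridge Tracts in Math.\ 139, Cambridge Univ.\ Press, 2000.

\bibitem[AnKa]{AnKa} D.~V.~Anosov and A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans.\ Moscow Math.\ Soc.\ 23 (1970), 1--35.

\bibitem[ArOrWe]{ArOrWe} P.~Arnoux, D.~S.~Ornstein and B.~Weiss, \emph{Cutting and stacking, interval exchanges and geometric models}, Israel J.\ Math.\ 50 (1985), 160--168.

\bibitem[BrGa]{BrGa} Y.~Brenier and W.~Gangbo, \emph{$L^p$ approximation of maps by diffeomorphisms}, Calc.\ Var.\ Partial Differential Equations 16 (2003), 147--164.

\bibitem[ChKa]{ChKa} J.~R.~Choksi and S.~Kakutani, \emph{Residuality of ergodic measurable transformations and of ergodic transformations which preserve an infinite measure}, Indiana Univ.\ Math.\ J.\ 28 (1979), 453--469.

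\bibitem[FoWe]{FoWe} M.~Foreman and B.~Weiss, \emph{A symbolic representation for Anosov--Katok systems}, J.\ Anal.\ Math.\ 137 (2019), 603--661.

\bibitem[GrSh]{GrSh} R.~E.~Greene and K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans.\ Amer.\ Math.\ Soc.\ 255 (1979), 403--414.

\bibitem[Ha]{Ha} P.~R.~Halmos, \emph{Lectures on ergodic theory}, Math.\ Soc.\ of Japan, 1956.

\bibitem[KaPa]{KaPa} S.~Kakutani and W.~Parry, \emph{Infinite measure preserving transformations with ``mixing''}, Bull.\ Amer.\ Math.\ Soc.\ 69 (1963), 752--756.

\bibitem[Ka]{Ka} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann.\ of Math.\ 110 (1979), 529--547.

\bibitem[Ku]{Ku} A.~G.~Kushnirenko, \emph{An upper bound for the entropy of a classical dynamical system}, Soviet Math.\ Dokl.\ 6 (1965), 360--362.

\bibitem[LiTh]{LiTh} D.~A.~Lind and J.-P.~Thouvenot, \emph{Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations}, Math.\ Systems Theory 11 (1977/78), 275--282.

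\bibitem[MSTr]{MSTr} A.~M\'alaga Sabogal and S.~Troubetzkoy, \emph{Infinite ergodic index of the Ehrenfest wind-tree model}, Comm.\ Math.\ Phys.\ 358 (2018), 995--1006.

\bibitem[vN]{vN} J.~von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann.\ of Math.\ 33 (1932), 587--642.

\bibitem[Op]{Op} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OxUl]{OxUl} J.~C.~Oxtoby and S.~M.~Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann.\ of Math.\ 42 (1941), 874--920.

\bibitem[Tr]{Tr} S.~Troubetzkoy, \emph{Approximation and billiards}, arXiv:math/0611599.

\bibitem[Wh]{Wh} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans.\ Amer.\ Math.\ Soc.\ 36 (1934), 63--89.

\end{thebibliography}

\end{document}
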